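# One linear system is as hard as matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solving a single $n\times n$ linear system over a field of characteristic zero takes $\Omega(n^\omega)$ arithmetic operations, where $\omega$ is the exponent of matrix multiplication. The exponent of linear system solving is therefore exactly $\omega$. The bound holds for one coordinate of the solution, on almost every input, and for algorithms that may branch and extract roots.

We also prove the real RAM rank-finding conjecture of Bafna and Vyas for dense matrices. In the same model, a randomized algorithm needs $\Omega(n^\omega)$ operations to guarantee any relative residual bounded away from 1, even for positive definite systems. The method gives tight exponents for banded systems and planar effective resistance. On the word RAM, a separate elementary reduction shows that approximate solving is as hard as integer matrix multiplication.

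## 1. Introduction

A nonsingular system $Xx=b$ can be solved with $n^{\omega+o(1)}$ arithmetic operations [Str69, BH74]. At present $2\le\omega\le 9/4$ [OAI26]. Inversion, the determinant and kernel bases are known to have exponent exactly $\omega$ [BS83, BKL91; BCS97, Ch. 16].

For linear systems the converse has been missing. Lim [Lim21, Example 3.10], citing Strassen [Str90], records as open whether one system can be solved faster than matrices can be multiplied. Lower bounds are known in restricted models, such as matrix-vector queries [DEM26].

Lacking a reduction from matrix multiplication, Bafna and Vyas [BV21] conjectured that computing rank on the real RAM takes $\Omega(n^\omega)$ time. They deduced that finding $x$ with $\|Xx-b\|\le(1-1/\mathrm{poly}(n))\|b\|$ takes $\tilde\Omega(n^\omega)$ time. For positive semidefinite systems they used a stronger conjecture. We prove the missing converse and make these results unconditional.

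### 1.1 Results

Let $k$ be a field of characteristic zero, and let the inputs lie in an extension of $k$. A *computation* is a finite sequence of *values* in that extension. Inputs, elements of $k$, and $k$-linear combinations of earlier values are free. Each of the following *nonscalar steps*, applied to earlier values $u,w$, costs one:

- the product $uw$;
- the quotient $u/w$, where $w\ne0$;
- any root $y$ of $y^q=w$, for any integer $q\ge2$.

Write $\underline R(h)$ for the border rank of $h\times h$ matrix multiplication. It satisfies $\underline R(h)\ge h^\omega$ for every $h$ [Bin80]. For $n\ge3$ put
$$\Lambda(n)=\frac{\underline R(\lfloor n/3\rfloor)-4}{8}=\Omega(n^\omega).$$
Call inputs *generic* if they are algebraically independent over $k$.

**Theorem 1 (exact solving).** Let $X$ be a generic $n\times n$ matrix or a generic symmetric $n\times n$ matrix. Let $b,c\in k^n$ be nonzero. Every computation of $c^TX^{-1}b$ costs at least $\Lambda(n)$.

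If $b$ is a vector of further indeterminates, adjoin them to $k$. A run of a branching algorithm is a computation, and almost every real matrix is generic over the algorithm's constants. So the bound applies to almost every real input, including matrices arbitrarily close to the identity.

Our *real RAM* has arithmetic, real roots, comparisons, the floor function, real constants and random reals. It halts on every input, which a clock can ensure. Section 6 gives the formal definition.

**Theorem 2 (rank and approximate solving).** Fix $n\ge3$, any $\gamma\in(0,1)$, a nonzero $b\in\mathbb R^n$ and a norm on $\mathbb R^n$. Suppose a randomized real RAM algorithm makes at most $s$ nonscalar steps on every run and does one of the following.

- **(a)** For every positive semidefinite $X$, it decides whether $X$ is singular with probability at least $\frac12+\gamma$.
- **(b)** For every nonsingular symmetric $X$, it decides whether $X$ is positive definite with probability at least $\frac12+\gamma$.
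- **(c)** For every positive definite $X$, it outputs $x$ with $\|Xx-b\|\le(1-\gamma)\|b\|$ with probability at least $\gamma$.
- **(d)** For every positive definite $X$, it outputs a finite upper bound on $\|X^{-1}\|_2$ with probability at least $\gamma$.

Then $s\ge\Lambda(n)$.

Part (a) proves Conjecture 1 of [BV21]. Part (c) gives their real RAM bounds for general, positive semidefinite and $L_p$ systems with no hypothesis, and $\gamma$ may shrink with $n$ at any rate. The threshold in (c) is sharp: a suitable multiple of $b$ achieves $\|Xx-b\|_2<\|b\|_2$ in $O(n^2)$ operations.

**Theorem 3 (structured systems).**

- **(a)** Let $9\le w\le n$. Let $X$ be an $n\times n$ matrix that is generic subject to $X_{ij}=0$ for $|i-j|\ge w$. Computing $X^{-1}\mathbf 1$ costs $\Omega(nw^{\omega-1})$.
- **(b)** For every large $V$ there is a planar graph with at most $V$ vertices, maximum degree 4 and two terminals, for which computing the effective resistance from generic edge conductances costs $\Omega(V^{\omega/2})$.

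With fast matrix multiplication, block elimination and nested dissection [LRT79] attain these exponents. Part (b) contrasts with the nearly linear time *approximate* Laplacian solvers [ST14].

**Theorem 4 (word RAM).** Let $\gamma=1/\mathrm{poly}(n)$. Multiplying two $n\times n$ matrices of $O(\log n)$-bit integers reduces deterministically to one instance of either problem below. In both, $L$ is a matrix of order $3n+1$ with $O(\log n)$-bit integer entries.

- **(a)** Given nonsingular $L$, find a rational $x$ with $\|Lx-e_1\|_2\le1-\gamma$.
- **(b)** Given $L$ with condition number at most 3, solve $Lx=e_1$ exactly.

The reduction runs in time nearly linear in $n^2$ plus the length of the solver's output.

This bases the word RAM hardness result of [BV21] on integer matrix multiplication instead of a rank conjecture. Both problems can be solved in $n^{\omega+o(1)}$ bit operations [Sto05].

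### 1.2 Method and relation to earlier work

The classical lower bound for the determinant differentiates the output [BS83]. This fails for $c^TX^{-1}b$. Its gradient has rank one, and its Taylor terms of any fixed order need only $O(n^2)$ multiplications. We find matrix multiplication in the *intermediate* values instead.

We run the computation on a matrix whose singular values lie on $n$ infinitely separated scales. The solution detects the smallest scale. We prove two facts:

1. A computation that detects the smallest scale detects every scale.
2. If every scale is detected, then a linear combination of logarithms of computed values has a cubic Taylor term that degenerates to matrix multiplication.

The closest earlier result is due to Andrews [And22], building on Andrews and Forbes [AF22]. He shows that every nonzero *polynomial* in the ideal of $r\times r$ minors needs $\Omega(\underline R(r))$ multiplications. Their proof degenerates the polynomial to a product of leading principal minors and extracts a trace. Our second step adapts that idea to valuations.

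For general matrices and programs without roots, with additions counted, an $\Omega(n^\omega)$ bound for solving can also be deduced from [And22]: clearing denominators produces a nonzero multiple of $\det X$. We have not seen this consequence stated. The root-free case of Theorem 2(a) is similarly close to [And22] and to work on randomized membership tests for determinantal varieties [BKL93].

That route fails with roots, which Cholesky and QR factorizations use, because eliminating each root by taking a norm can double the cost. Our first step avoids this loss. It also handles symmetric inputs and direct sums, which Theorems 2 and 3 need. The proofs below do not invoke [And22, AF22].

## 2. The graded matrix

### Border rank

Let $\underline R_m(h)$ be the border rank of the direct sum of $m$ copies of the trilinear form $\sum_{i,j,l\le h}x_{ij}y_{jl}z_{il}$. We use two standard facts.

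- $\underline R_m(h)\ge mh^\omega$. This is a case of Schönhage's asymptotic sum inequality [Sch81; BCS97, Ch. 15].
- The forms of border rank at most $r$ are the Zariski closure of those of rank at most $r$ [BCS97, Ch. 20]. This closure is cut out by polynomials over $\mathbb Q$, which vanish on all forms of rank at most $r$ over any field of characteristic zero.

### Hahn series

Partition $\{1,\dots,N\}$ into consecutive intervals, called *blocks*. Theorems 1 and 2 use a single block.

Let $A,B$ be block-diagonal $N\times N$ matrices whose entries inside the blocks are independent indeterminates. In the *symmetric case*, take $B=A$ instead. Write $a_j,b_j$ for their columns. Let $K$ be an algebraic closure of $k(A,B)$.

Order $\mathbb Q^N$ by declaring a vector positive when its **last** nonzero coordinate is positive. Let $H$ be the field of Hahn series
$$f=\sum_{\lambda\in\mathbb Q^N}c_\lambda t^\lambda,\qquad c_\lambda\in K,$$
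with well-ordered support. We use three standard properties.

- A Hahn field with algebraically closed coefficient field and divisible exponent group is algebraically closed [Mac39].
- A series with positive support can be substituted into any formal power series, and each monomial receives finitely many contributions [Neu49].
- Grouping terms identifies $H$ with the Hahn field in $t_{e+1},\dots,t_N$ over the Hahn field in $t_1,\dots,t_e$.

For $f\ne0$, let $v(f)\in\mathbb Q^N$ be the least exponent in its support, and let $v_i(f)$ be the $i$th coordinate of $v(f)$. Let $\mathcal O=\{v\ge0\}$ and $\mathfrak m=\{v>0\}$, both including $0$. Then $\mathcal O/\mathfrak m=K$, and $t_i/t_j\in\mathfrak m$ whenever $i>j$.

Put $T=\operatorname{diag}(t_1,\dots,t_N)$ and
$$Z=AT^2B^T=\sum_j t_j^2a_jb_j^T.$$
The blocks of $Z$ are jointly generic matrices, or jointly generic symmetric matrices in the symmetric case. Indeed, over $\bar k$ every matrix has the form $AB^T$, and every symmetric matrix has the form $AA^T$.

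**Theorem 5.** Consider a computation of cost $s$ in $H$, with constants in $k$, whose inputs are the entries of $Z$. Let $J_1,\dots,J_m$ be distinct blocks, each of size at least $3h$. Suppose that for each $\beta\le m$ the computation contains a nonzero value $g_\beta$ with $v_{\max J_\beta}(g_\beta)\ne0$. Then
$$8s+4m\ge\underline R_m(h).$$

The next two sections prove this. Let $W$ be the set consisting of the divisors, the nonzero radicands, and $g_1,\dots,g_m$.

## 3. No scale can be skipped

**Lemma 6.** For every $i\in J_1\cup\dots\cup J_m$, some $w\in W$ has $v_i(w)\ne0$.

*Proof.* Let $i\in J_\beta$, $e=\max J_\beta$ and $S=\{i,\dots,e\}$.

Let $K'\subseteq K$ be the algebraic closure of the field generated over $k$ by the entries of $a_j,b_j$ with $j\notin S$. Let $F\subseteq H$ be the Hahn field in $t_1,\dots,t_{i-1}$ over $K'$. It is algebraically closed. The indeterminates in the columns indexed by $S$ are algebraically independent over $K'$. Comparing coefficients shows that they remain so over $F$.

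Put $Y=\sum_{j\in S}t_j^2a_jb_j^T$. For a matrix $y$ of variables, define
$$R=\{\Phi(Y):\Phi\in F[[y]]\}\subseteq H.$$
Let $R^*\subseteq H$ be the ring of Hahn series in $t_{e+1},\dots,t_N$ with coefficients in $R$. It contains $k$ and every entry of $Z$.

**Claim.** If $0\ne f\in R^*$ and $v_i(f)=0$, then $v_e(f)=0$. Moreover $1/f$ and all roots of $f$ lie in $R^*$.

To prove the claim, let $t^\sigma\Phi(Y)$ be the leading term of $f$ as a series in $t_{e+1},\dots,t_N$. Expand
$$\Phi(Y)=\sum_{\alpha\in\mathbb N^S}c_\alpha t^\alpha,\qquad c_\alpha\in F[a_j,b_j:j\in S].$$
Permuting the triples $(t_j,a_j,b_j)$, $j\in S$, fixes $Y$. Hence the set $\{\alpha:c_\alpha\ne0\}$ is invariant under permutations of $S$. Its least element $\alpha$ must satisfy
$$\alpha_i\ge\alpha_{i+1}\ge\dots\ge\alpha_e\ge0,$$
because otherwise a transposition would produce a smaller element.

This $\alpha$ is the restriction of $v(f)$ to $S$. So $v_i(f)=0$ forces $\alpha=0$. In particular $v_e(f)=0$ and $\Phi(0)=c_0\ne0$.

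Since $F$ is algebraically closed of characteristic zero, the binomial series gives an inverse of $\Phi$, and roots of every order, in $F[[y]]$. We can therefore write
$$f=t^\sigma\Phi(Y)(1+\xi),$$
where $\xi\in R^*$ has positive support as a series in $t_{e+1},\dots,t_N$. Each of the three factors has an inverse and roots of every order in $R^*$. All roots of unity lie in $K'$. This proves the claim.

Now suppose that $v_i(w)=0$ for every $w\in W$. By the claim and induction along the computation, every value lies in $R^*$. Applying the claim to $g_\beta$ gives $v_e(g_\beta)=0$, a contradiction. ∎

Finitely many proper subspaces do not cover $\mathbb Q^W$. So Lemma 6 gives rational numbers $r_w$ such that
$$\mu=\sum_{w\in W}r_w\,v(w)\quad\text{satisfies}\quad\mu_i\ne0\ \text{ for all } i\in J_1\cup\dots\cup J_m.\tag{1}$$

## 4. Many scales force matrix multiplication

In each $J_\beta$ choose three consecutive disjoint intervals of length $h$. Let $E$ be the symmetric $N\times N$ matrix with one new variable $E_{ij}=E_{ji}$ for each pair of indices in two different intervals of the same block. All other entries of $E$ are zero.

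The variables fall into three groups, according to whether they join intervals 1 and 2, intervals 2 and 3, or intervals 1 and 3. "Trilinear" refers to these groups. For $P\in H[[E]]$, let $P_d$ be its homogeneous part of degree $d$.

Factor
$$I+E=LDL^T$$
over $\mathbb Q[[E]]$, with $L$ unit lower triangular and block-diagonal, and $D=\operatorname{diag}(d_i)$. Both $L$ and $D$ equal $I$ at $E=0$. Put $\rho_i=\frac12\log d_i$.

Let $E_{\le l}$ be the leading $l\times l$ submatrix of $E$. Then $d_1\cdots d_l=\det(I+E_{\le l})$, whose logarithm has cubic part $\frac13\operatorname{tr}E_{\le l}^3$. Since $E$ has zero diagonal,
$$(\rho_l)_3=\sum_{i<j<l}E_{ij}E_{jl}E_{il}.\tag{2}$$

### 4.1 Taylor expansion at the graded matrix

**Lemma 7.** There is a $k$-algebra homomorphism $\varphi:H\to H[[E]]$ with the following properties.

1. The constant term of $\varphi(f)$ is $f$.
2. $\varphi(Z)=AT(I+E)TB^T$. In particular its entries are affine in $E$.
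3. For $f\ne0$, the series $\log(\varphi(f)/f)$ has coefficients in $\mathcal O$, and
$$\log(\varphi(f)/f)\equiv\sum_i v_i(f)\rho_i\pmod{\mathfrak m}.$$

*Proof.* Let $z$ range over the indeterminates in $A$ and $B$. Each $\partial/\partial z$ extends uniquely to $K$, and then coefficientwise to $H$. Define further derivations by $\theta_i(ct^\lambda)=\lambda_ict^\lambda$. All these derivations commute, vanish on $k$, and do not enlarge supports.

Let $M=TLT^{-1}$. Below the diagonal its entries are $L_{ij}t_i/t_j$ with $i>j$. So the entries of $M-I$ have zero constant term and all their coefficients in $\mathfrak m$. For an indeterminate $z$ of $A$ or $B$, let $\delta_z$ be the corresponding entry of $A(M-I)$ or $B(M-I)$.

In multi-index notation, define
$$\varphi(f)=\sum_{\alpha,\nu}\frac{\delta^\alpha\rho^\nu}{\alpha!\,\nu!}\,\partial^\alpha\theta^\nu f.$$
With formal variables in place of $\delta$ and $\rho$, this is a homomorphism by the Leibniz rule. Substituting series with zero constant term preserves that property. Property 1 is immediate.

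We have $\varphi(A)=AM$, $\varphi(B)=BM$ and $\varphi(t_i^2)=t_i^2\exp(2\rho_i)=t_i^2d_i$. Hence
$$\varphi(Z)=A(TLT^{-1})\,T^2D\,(T^{-1}L^TT)B^T=AT(I+E)TB^T.$$

Finally, every $\partial^\alpha\theta^\nu f/f$ lies in $\mathcal O$. The terms of $\varphi(f)/f$ with $\alpha\ne0$ therefore vanish modulo $\mathfrak m$. Also $\theta^\nu f/f\equiv v(f)^\nu\pmod{\mathfrak m}$. Thus
$$\varphi(f)/f\equiv\exp\Big(\sum_i v_i(f)\rho_i\Big)\pmod{\mathfrak m}.$$
Taking logarithms proves property 3. ∎

With the numbers $r_w$ from (1), put
$$\Psi=\sum_{w\in W}r_w\log(\varphi(w)/w)\in\mathcal O[[E]].$$

### 4.2 The cubic term has small rank

The next lemma is a form of the Baur–Strassen argument [BS83].

**Lemma 8.** The trilinear part of $\Psi_3$ has rank at most $8s+4m$ over $H$.

*Proof.* Let $\mathcal I\subseteq H[E]$ be the ideal with the following generators:

- $\varphi(u)_1\varphi(w)_1$ for each step $uw$ or $u/w$;
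- $\varphi(w)_1^2$ for each $w\in W$.

There are at most $2s+m$ generators, and each is a product of two linear forms.

Let $\mathcal A$ be the set of series $P$ with $P_2,P_3\in\mathcal I$. It is an $H$-linear space containing all affine functions. Expanding through degree three gives two closure rules.

- If $P,Q\in\mathcal A$ and $P_1Q_1\in\mathcal I$, then $PQ\in\mathcal A$.
- If $Q\in\mathcal A$ and $Q_1^2\in\mathcal I$, then every power series in $Q-Q_0$ lies in $\mathcal A$.

When $Q_0\ne0$, the second rule covers $1/Q$, every root of $Q$, and $\log(Q/Q_0)$. The linear part of $1/Q$ is a multiple of $Q_1$, so the two rules together cover quotients. A root of zero is zero.

By Lemma 7(2), the images of the inputs lie in $\mathcal A$. By induction, $\varphi(u)\in\mathcal A$ for every value $u$. Hence $\Psi\in\mathcal A$.

It follows that $\Psi_3$ is a sum of at most $2s+m$ products of three linear forms. Each product is a combination of four cubes:
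$$24xyz=\sum_{\sigma,\tau=\pm1}\sigma\tau\,(x+\sigma y+\tau z)^3.$$
The trilinear part of the cube of a linear form has rank at most one. ∎

*Proof of Theorem 5.* By Lemma 7(3) and (2),
$$\Psi_3\equiv\sum_{i<j<l}\mu_l\,E_{ij}E_{jl}E_{il}\pmod{\mathfrak m}.\tag{3}$$
A term on the right can be nonzero only when $i,j,l$ lie in the first, second and third intervals of one block. By (1), we may absorb $\mu_l$ into $E_{il}$. The right side is then the direct sum of $m$ copies of $h\times h$ matrix multiplication.

By Lemma 8, the trilinear part of $\Psi_3$ satisfies all the rational equations for border rank at most $8s+4m$. Its coefficients lie in $\mathcal O$, so its reduction (3) satisfies them too. ∎

## 5. Exact solving

A computation on generic inputs can be moved to any generic inputs in $H$. Its values are algebraic over the field generated by the inputs, and $H$ is algebraically closed. So the substitution of inputs extends to a field embedding, which preserves every step.

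*Proof of Theorem 1.* Use one block of size $n$ and move the computation to $Z$. Its output is
$$g=c^TZ^{-1}b=\sum_j t_j^{-2}\,(B^{-1}c)_j\,(A^{-1}b)_j.$$
The coefficient of $t_n^{-2}$ is nonzero, because $b,c\ne0$ and each of $A,B$ is generic. So $v_n(g)=-2$. Apply Theorem 5 with $m=1$ and $h=\lfloor n/3\rfloor$. ∎

For Theorem 3 we append $1\times1$ blocks to $Z$ and use their entries as infinitesimals. Let $\varepsilon$ be the list of entries of some final $1\times1$ blocks. Let $f$ be a rational function of the entries of $Z$ whose numerator and denominator both remain nonzero at $\varepsilon=0$. Then
$$v(f)=v(f|_{\varepsilon=0}).\tag{4}$$
Indeed, in either polynomial, every term containing an entry of $\varepsilon$ has larger valuation than the sum of the remaining terms.

*Proof of Theorem 3(a).* Take $m=\lfloor n/w\rfloor$ blocks $Z_1,\dots,Z_m$ of size $w$. Form the $n\times n$ matrix $\operatorname{diag}(Z_1,\dots,Z_m,I)$. Add a separate infinitesimal at every band position outside $Z_1,\dots,Z_m$. The band entries are now generic, and they are obtained from $Z$ by free steps.

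Let $g_\beta$ be the first solution coordinate in block $\beta$. By (4), it has the same valuation as $e_1^TZ_\beta^{-1}\mathbf 1$. That valuation equals $-2$ at the last index of the block. Theorem 5 gives
$$8s+4m\ge m\lfloor w/3\rfloor^\omega.$$
Since $w\ge9$, this is $s=\Omega(nw^{\omega-1})$. ∎

*Proof of Theorem 3(b).* Draw lines $\ell_0,\dots,\ell_n$ in general position. Replace each crossing by a wheel with one hub and four rim vertices, one on each of the four rays at the crossing. Along each line, join the facing rim vertices of consecutive wheels by a *link*. The graph is planar, has maximum degree 4, and has $5\binom{n+1}2$ vertices. The terminals are a rim vertex on $\ell_0$, which we ground, and a rim vertex on $\ell_1$.

Work in the symmetric case. Let $X$ be the first block of $Z$, of size $n$. Follow it by an infinitesimal $\eta$, and then by one infinitesimal for each edge. Put
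$$c_{ij}=-X_{ij}\quad(1\le i<j\le n),\qquad c_{0i}=\sum_jX_{ij}.$$
Then $X$ is the Laplacian of the complete graph with conductances $c_{ij}$, grounded at vertex $0$.

Give each link conductance $1/\eta$, each spoke $4/\eta$, and each rim edge $-1/\eta$. At the crossing of $\ell_i$ and $\ell_j$, add $c_{ij}$ to one rim edge. Finally add to each edge its own infinitesimal. The conductances are now generic, and computing them costs one division. Their signs do not matter, since effective resistance is a rational function.

To find the valuation of the resistance, set the edge infinitesimals to zero. Eliminating a hub adds conductance $(4/\eta)^2/(16/\eta)=1/\eta$ between every pair of its rim vertices. This cancels the negative rim terms and joins the two opposite pairs. Each line thus becomes a path with conductances $1/\eta$, and paths $i$ and $j$ are joined by one edge of conductance $c_{ij}$.

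Choose a rational basis of the grounded potentials that starts with the indicator vectors of paths $1,\dots,n$. In this basis the Laplacian form is
$$\begin{pmatrix}X&C\\ C^T&\eta^{-1}P+C'\end{pmatrix},$$
where $P$ is rational and positive definite, and $C,C'$ do not depend on $\eta$. Its inverse is $\operatorname{diag}(X^{-1},0)+O(\eta)$. So the resistance is $(X^{-1})_{11}+O(\eta)$.

By two applications of (4), the output has $v_n=-2$. Theorem 5 gives $s+1\ge\Lambda(n)$. Take $n=\Theta(\sqrt V)$. ∎

## 6. The real RAM

Once $n$ and the random seed are fixed, an algorithm is a computation tree. Its nodes perform arithmetic, extract real roots, test signs, or branch on the floor of a value. An illegal operation halts the run with failure. Every input follows a finite path.

The tree is countable, so its constants lie in a countable field $k\subseteq\mathbb R$, which may depend on the seed. We assume that the outcome is jointly measurable in the seed and the input, as it is for every RAM program. Discrete computation is unrestricted and free.

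We show that a cheap tree behaves analytically near almost every singular positive semidefinite matrix.

**Lemma 9.** Fix a tree on symmetric $n\times n$ inputs that makes fewer than $\Lambda(n)$ nonscalar steps on each run. Let $G\in\mathbb R^{n\times(n-1)}$ be generic over $k$, and put $X_0=GG^T$. Then all symmetric matrices in some neighborhood of $X_0$ follow the same path, and all values on that path are analytic there.

*Proof.* Let $k_1$ be the algebraic closure of $k(G)$ in $\mathbb C$. Write $X=X_0+y$, with $y$ a symmetric matrix of variables. We follow the path of $X_0$ and maintain three properties:

- all nearby inputs reach the current node;
- every value so far is analytic near $X_0$, with Taylor series in $k_1[[y]]$;
- every value so far is algebraic over $k(X)$.

Linear steps and products preserve these properties. At any other node, let $g$ be the divisor, the radicand or the tested value. At a floor node applied to $u$, let $g=u-\lfloor u(X_0)\rfloor$.

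If $g(X_0)\ne0$, or if $g$ vanishes identically near $X_0$, then all nearby inputs behave alike at this node. Either they all halt with failure, or the properties persist. It remains to exclude the case where $g$ is a nonzero series with zero constant term.

Construct $H$ and $Z$ in the symmetric case with one block of size $n$. The entries of the matrix $(t_1a_1,\dots,t_{n-1}a_{n-1})$ are algebraically independent over $k$. Sending $G$ to this matrix therefore extends to an embedding of $k_1$ in the Hahn field in $t_1,\dots,t_{n-1}$ over $K$. Extend it to a ring homomorphism
$$\iota:k_1[[y]]\to H,\qquad y\mapsto t_n^2a_na_n^T.$$

Then $\iota(X)=Z$. Every earlier divisor has nonzero constant term, so it has nonzero image. Earlier floors are integer constants. Hence $\iota$ maps the path so far to a computation from $Z$ of cost less than $\Lambda(n)$ that contains $\iota(g)$.

Since $g$ is nonzero and algebraic over $k(X)$, it satisfies an equation $\sum_jp_j(X)g^j=0$ with $p_j\in k[X]$ and $p_0\ne0$. As $Z$ is generic, $p_0(Z)\ne0$, and so $\iota(g)\ne0$. Since $g$ has zero constant term, $v_n(\iota(g))>0$. This contradicts Theorem 5. ∎

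*Proof of Theorem 2.* Suppose $s<\Lambda(n)$. Treat the entries of $b$ as constants.

Consider the matrices $G\in\mathbb R^{n\times(n-1)}$ of rank $n-1$ with
$$\operatorname{dist}(b,\operatorname{col}G)>(1-\gamma)\|b\|.\tag{5}$$
If $\psi$ is a linear functional with kernel $\operatorname{col}G$, this distance is $|\psi(b)|/\|\psi\|_*$. So these matrices form an open set, which is nonempty by the Hahn–Banach theorem.

Draw $G$ from a density on this set, independently of the seed. Put $X_\delta=GG^T+\delta I$. For each seed, almost every $G$ is generic over the field of constants. So Lemma 9 applies almost surely.

Let $\delta$ tend to $0$ along a positive sequence. In each case below, bounded convergence gives a contradiction.

**(a)** Almost surely, the answers on $X_0$ and $X_\delta$ eventually agree. The correct answers differ, so the algorithm's answers must differ with probability at least $2\gamma$.

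**(b)** Use the same argument with $X_\delta$ and $X_{-\delta}$. The first is positive definite. The second has a negative eigenvalue and is almost surely nonsingular.

**(c)** Almost surely, either the runs on $X_\delta$ eventually halt with failure, or their outputs $x_\delta$ converge. In the second case $X_\delta x_\delta$ converges to a point of $\operatorname{col}G$. By (5), the residual is eventually too large. So the success probability tends to $0$.

**(d)** Almost surely, any outputs remain bounded as $\delta\to0$, while $\|X_\delta^{-1}\|_2=1/\delta$. So the success probability tends to $0$. ∎

For constant $\gamma$, truncating runs and applying Markov's inequality gives the same $\Omega(n^\omega)$ bound for expected running time.

## 7. The word RAM

This reduction is independent of the preceding sections. It makes the solver carry out a Kronecker substitution.

*Proof of Theorem 4.* Let $P,Q$ be integer matrices with entries of absolute value at most $U=\mathrm{poly}(n)$, where $U\ge1$. Let $\beta$ be the least power of two with $\beta\ge64n^2U^2/\gamma$. The unknowns are a scalar $w_0$ and vectors $w,y,z\in\mathbb R^n$.

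**(a)** Use the unit lower triangular system
$$w_0=1,\qquad w_j-\beta w_{j-1}=0\ \ (1\le j\le n),\qquad y-Qw=0,\qquad z-Py=0.$$
Truncate the solver's output to $O(\log n)$ binary places, enough to keep every residual at most $1-\gamma/2$ in absolute value. The equations then force every coordinate to have $O(n\log n)$ bits. They also give $w_0\ge\gamma/2$.

Put $\theta=w_n/\beta^n$. Telescoping gives, for $0\le j\le n$,
$$|w_j-\theta\beta^j|\le\sum_{l>j}\beta^{j-l}\le\frac1{\beta-1}\le\frac\gamma4.$$
In particular $\theta\ge\gamma/4$. With $p=(\beta,\dots,\beta^n)^T$, we obtain
$$\|y-\theta Qp\|_\infty\le2nU,\qquad\|z-\theta PQp\|_\infty\le3n^2U^2.$$
Therefore
$$\Big|\frac{z_i}{\theta\beta}-\sum_{j=1}^n(PQ)_{ij}\,\beta^{j-1}\Big|\le\frac{12n^2U^2}{\gamma\beta}<\frac12.$$

Rounding recovers the integer sum. Since $|(PQ)_{ij}|<\beta/2$, its balanced base-$\beta$ digits are row $i$ of $PQ$. Fast integer arithmetic takes $\tilde O(n)$ time per row.

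**(b)** Use the system
$$\beta w_0=1,\qquad\beta w_j-w_{j-1}=0,\qquad\beta y-Qw=0,\qquad\beta z-Py=0.$$
Its matrix is $\beta I-C$ with $\|C\|_2\le1+2nU\le\beta/2$, so its condition number is at most 3. The exact solution has $z_i=\sum_j(PQ)_{ij}\beta^{-j-3}$. Read off the digits as before. ∎

## 8. Scope of the results

The hard instances in Theorem 2(c) are extremely ill-conditioned. Superpolynomial condition numbers are unavoidable there unless $\omega=2$. The reason is the folklore trick of packing many integers into one unit-cost register.

**Proposition 10.** Given a real matrix $X$, a bound $\kappa$ on its condition number, and $0<\epsilon<1/2$, a real RAM can find $x$ with $\|Xx-b\|_2\le\epsilon\|b\|_2$ in $O(n^2\log^2(n\kappa/\epsilon))$ operations.

*Proof.* To multiply matrices $P,Q$ of $\ell$-bit integers, compute $P(Qp)$, with $p$ as in Section 7 and $\log\beta=O(\ell+\log n)$. Extract the digits from the top by comparisons and subtractions. This takes $O(n^2(\ell+\log n))$ operations. By rounding first, we can multiply real matrices of norm at most 2 to within spectral error $\delta$ in $O(n^2\log(n/\delta))$ operations.

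Scale the system so that $\|X\|_F=1$, and put $C=I-X^TX$. Then $\|C\|_2\le1-1/(n\kappa^2)$. The vector
$$x=\prod_{j<J}(I+C^{2^j})\,X^Tb$$
has residual $(I-XX^T)^{2^J}b$. This has norm at most $\epsilon\|b\|_2/2$ for some $J=O(\log(n\kappa/\epsilon))$.

Take $\delta=\epsilon/(2J\cdot12^J)$. Approximate repeated squaring computes each $C^{2^j}$ with error at most $4^j\delta\le1$. Apply the resulting factors to $X^Tb$ one at a time. The error in $x$ is at most $J\cdot12^J\delta\|b\|_2=\epsilon\|b\|_2/2$. ∎

Consequently, the real RAM bound for *well-conditioned* approximate solving, which [BV21] derive from a further hypothesis, is false unless $\omega=2$.

Three questions are not settled here.

1. **Positive characteristic.** The proof needs the weights in (1) to be nonzero in the field. In characteristic $p$, the relevant valuations could be divisible by $p$.
2. **Short outputs on the word RAM.** Theorem 4 uses solutions with $\tilde O(n)$ bits per coordinate. It does not cover rank, or polynomially conditioned systems at inverse-polynomial accuracy.
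3. **General sparse systems.** Theorem 3(b) gives $\Omega(m^{\omega/2})$ for $m$ nonzeros, short of the quadratic bound conjectured in [BV21]. Kelner [Kel26] recently attained $\tilde O(mn)$ bit operations for polynomially conditioned systems at inverse-polynomial accuracy.
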